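\documentclass[10pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\DCoh}{DCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QC}{QC}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bQ}{\mathbf Q}

\title{Spectral affine character sheaves over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

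\begin{document}

\begin{abstract}
We compute the categorical trace of the spectral affine Hecke category of a split reductive group over $\ZZ$ and over every field. It consists of the coherent sheaves on the commuting stack whose self-extensions vanish in large degree. The same holds for the Frobenius-twisted trace and the stack of tame Langlands parameters. Away from the torsion primes of the dual group, this is the condition of nilpotent singular support found by Ben-Zvi, Nadler and Preygel in characteristic zero. For $\mathrm{SL}_2$ in characteristic $2$ it is strictly stronger. The key tool is Tits' center conjecture for spherical buildings, which is now a theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a split reductive group with Langlands dual $G^\vee$. In characteristic zero, the affine Hecke category of $G^\vee$ can be described by coherent sheaves on the Steinberg stack of $G$ \cite{Bez,DT}. Ben-Zvi, Nadler and Preygel \cite[Theorem 4.4.1]{BNP} identified its trace with the coherent sheaves of nilpotent singular support on the commuting stack. This is their spectral model for affine character sheaves.

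Modular versions of these categories now play a role in local Langlands theory and in the study of commuting schemes \cite{BR,Zhu,SY}. The main result of this paper computes the trace with integral coefficients and in every characteristic. The answer is a finiteness condition on Ext groups. We first state it, then compare it with singular support, and finally discuss earlier work and the method.

\subsection{Traces}

Let $k$ be a field, or a Dedekind domain whose fraction field has characteristic zero. Let $G$ be split over $k$, with Borel subgroup $B$. Fix an integer $q\geq1$ invertible in $k$. Consider the adjoint quotients $X=B/B\to Y=G/G$ and the $q$th power map $\phi$ of $Y$. Put
\[
\St=X\times_YX,\qquad \St_q=X\times_{\phi,Y}X,\qquad \mc H=\DCoh(\St),\qquad \mc H_q=\DCoh(\St_q).
\]
Convolution makes $\mc H$ a monoidal category and $\mc H_q$ a bimodule. The trace is
$\Tr(\mc H,\mc H_q)=\mc H\otimes_{\mc H\otimes\mc H^{rev}}\mc H_q$,
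formed in small idempotent complete $k$-linear stable categories.

\begin{defn}
Let $M=G\times G$, and let $c\colon M\to G$ be the map $c(a,b)=a^{-1}b^{-1}a^qb$. Set
\[
C=M\times_G\{1\},\qquad \Loc=\Loc_G=C/G.
\]
For a parabolic $P\supset B$, define $M_P=P\times P$ and $\Loc_P=(M_P\times_P\{1\})/P$. Let $\rho_P\colon\Loc_P\to\Loc$ be the natural proper map.
\end{defn}

For $q=1$, $\Loc$ is the commuting stack and $\Tr(\mc H,\mc H_1)$ is the usual trace of $\mc H$. For $q$ a prime power, $\Loc$ is the stack of tame Langlands parameters for $G^\vee$ over a local field with residue field $\mathbb F_q$. In all cases there is a correspondence
\[
\St_q\xleftarrow{\ \delta\ }\St_q\times_{X\times X}X=X\times_Y\Loc\xrightarrow{\ \pi\ }\Loc .
\]

\begin{theorem}\label{main}
The functor $\pi_*\delta^*$ induces a fully faithful functor $\Tr(\mc H,\mc H_q)\to\DCoh(\Loc)$. For $F\in\DCoh(\Loc)$, the following are equivalent.
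\begin{enumerate}
\item[(a)] $F$ lies in the essential image.
\item[(b)] $\Ext^n(F,F)=0$ for $n\gg0$.
\item[(c)] For each $F'\in\DCoh(\Loc)$, we have $\Ext^n(F,F')=0$ for $n\gg0$.
\item[(d)] $F$ lies in the thick subcategory generated by the $\rho_{P*}\Perf(\Loc_P)$, for $B\subset P\subset G$.
\end{enumerate}
\end{theorem}

There is no hypothesis on the characteristic, the center or the fundamental group. Condition (b) is preserved by every autoequivalence, so for $q=1$ the image is stable under $\mathrm{SL}_2(\ZZ)$.

\subsection{Singular support}

For $F\in\DCoh(\Loc)$, let $E(F)=\Ext^*_C(F,F)$ denote its self-extensions after pullback to $C$. The cohomology operators of the complete intersection $C$ make $E(F)$ a finitely generated graded $G$-equivariant module over $k[M]\otimes\Sym\mf g$, with $\mf g$ in degree $2$ \cite{Gu,AG}, \cite[VIII.2.2]{FS}. Its support is the singular support of $F$. It consists of triples $(a,b,v)\in M\times\mf g^*$ with $c(a,b)=1$ and $v\circ dc=0$.

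Let $\mc N\subset\mf g^*$ be the image of $G\times^B\mf b^\perp$. Let $\DCoh_{\mc N}(\Loc)$ consist of the objects whose singular support lies in $M\times\mc N$.

\begin{theorem}\label{nilp}
\begin{enumerate}
\item The image of $\Tr(\mc H,\mc H_q)$ is contained in $\DCoh_{\mc N}(\Loc)$. If the torsion primes of $G^\vee$ are invertible in $k$, then
\[
\Tr(\mc H,\mc H_q)\simeq\DCoh_{\mc N}(\Loc).
\]
\item The inclusion is strict for $G=\mathrm{SL}_2$, $q=1$ and $k$ a field of characteristic $2$.
\end{enumerate}
\end{theorem}

The torsion primes of $G^\vee$ are those dividing the torsion of $X^*(T)/\ZZ\Phi$, where $\Phi$ is the root system of $G$, together with the following, according to the simple factors of $G$ \cite{Dem}:
\[
2\ \text{ for } C_n\ (n\geq3),\ D_n\ (n\ge4),\ G_2;\qquad 2,3\ \text{ for } F_4,E_6,E_7;\qquad 2,3,5\ \text{ for } E_8.
\]
Thus the description of \cite{BNP} holds over $\ZZ$ for $\mathrm{GL}_n$, $\mathrm{PGL}_n$ and $\mathrm{SO}_{2n+1}$. It fails over $\mathbb F_2$ for $\mathrm{SL}_2$, and Theorem \ref{main} is its replacement.

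\begin{remark}
We do not know whether the inclusion in Theorem \ref{nilp} is strict at every torsion prime. We do not treat non-split groups, or the center of $\mc H$.
\end{remark}

\subsection{Earlier work and method}

A twisted form of the theorem of \cite{BNP}, again in characteristic zero, appears in \cite{BCHN}. The closest work with general coefficients is that of Zhu \cite{Zhu}, in which $Y$ is replaced by the stack of representations of tame inertia. There the trace embeds fully faithfully, and its image is described by generators. Our proof of full faithfulness follows \cite{BNP,Zhu}. What is new is the identification of the image, for which we know no earlier intrinsic description outside characteristic zero.

Condition (d) is modelled on generation by Eisenstein series in characteristic zero \cite[\S13]{AG}. Condition (b) recalls the theorem of Avramov--Buchweitz \cite{AvB} that a module over a complete intersection with bounded self-extensions is perfect. Nilpotent singular support with integral coefficients is the condition in the conjecture of Fargues--Scholze \cite{FS}. Torsion primes play a parallel role in Totaro's work on the cohomology of $G$ with coefficients in $\Sym\mf g^*$ \cite{To}.

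The argument of \cite{BNP} uses the fact that proper pushforwards generate everything that their singular support allows. For stacks in characteristic $\ell$ this is false. For $\mathrm{pt}\to B(\ZZ/\ell)$ the support condition is vacuous, yet one obtains only perfect complexes of $k[\ZZ/\ell]$-modules.

We argue as follows instead. An Adams resolution, as in the theory of descendable algebras \cite{Ma}, shows that an object satisfying (b) is built from complexes which extend to the locus $c\in B$. We then transport this Borel subgroup along $a$ and $b$, and pass to the convex hull of the resulting chambers in the building. The center conjecture produces a parabolic containing $a$ and $b$, from which our complexes are induced. It takes the place of the Jacobson--Morozov parabolic, or of Kempf's optimal parabolic \cite{Ke}.

\subsection{Standing assumptions}

Fiber products and functors are derived. Stacks are quotients of finite type derived $k$-schemes by smooth affine groups. We fix a split maximal torus $T\subset B$, with Weyl group $W$. The roots of $B$ are the negative ones, and $\mf n$ is the Lie algebra of its unipotent radical. Thick subcategories are closed under shifts, cones and retracts.

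We put $\QC^!=\operatorname{Ind}\DCoh$. Its bounded below part agrees with that of $\QC$. Schematic pushforwards and pullbacks of finite Tor-dimension extend continuously to $\QC^!$, and agree with the usual functors on bounded complexes. We use freely that a coherent object in the localizing subcategory generated by some coherent objects lies in the thick subcategory they generate.

\section{Generation and boundedness}

\subsection{D\'evissage}

\begin{lemma}\label{dev}
Let $\mc Z_0\subset\mc Z$ be a closed substack, $\Psi$ a continuous exact functor on $\QC^!(\mc Z)$, and $\mc D$ a localizing subcategory of its target. Suppose that every integral closed substack of $\mc Z_0$ has a dense open $u\colon U\to\mc Z$ with $\Psi(u_*\DCoh(U))\subset\mc D$. Then $\Psi(F)\in\mc D$ for every coherent $F$ supported on $\mc Z_0$.
\end{lemma}

\begin{proof}
Use Noetherian induction. We may assume that $F$ is a sheaf on an integral closed substack $Z$. The cone of $F\to u_*(F|_U)$ is bounded, and its cohomology sheaves are unions of coherent sheaves supported on $Z\setminus U$.
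\end{proof}

\begin{lemma}\label{solv}
Let $H=B\cap wBw^{-1}$, with $w\in W$.
\begin{enumerate}
\item On the adjoint quotient $H/H$, the structure sheaf of the identity lies in the thick subcategory generated by the characters of $H$.
\item Let $\mc V$ be a stack over $BH\times BH$, and let $r\colon\mc V'=\mc V\times_{BH\times BH}BH\to\mc V$. Then $r^*\DCoh(\mc V)$ generates $\DCoh(\mc V')$.
\item For any stack $\mc Z$, external product is an equivalence $\DCoh(\St)\otimes\DCoh(\mc Z)\simeq\DCoh(\St\times\mc Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There is a chain of normal subgroups from $H$ to $1$ with quotients $\Gm$ or $\mathbb G_a$. Each is cut out in the previous one by a nonzerodivisor which is semi-invariant under conjugation.

(2) We have $\mc V'\times_{\mc V}\mc V'=\mc V'\times_{BH}H/H$, and the diagonal corresponds to the identity of $H$. By (1) and base change, $F=\pr_{2*}(\pr_1^*F\otimes\OO_\Delta)$ lies in the thick subcategory generated by the $r^*r_*(F\otimes\chi)$, for characters $\chi$. Each $r_*(F\otimes\chi)$ is a colimit of coherent objects.

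(3) Full faithfulness is the K\"unneth formula. The stack $\St$ is stratified by the stacks $H/H$, for $w\in W$. By localization and d\'evissage, it suffices to show that external products generate $\DCoh(H/H\times\mc Z)$. Apply (2) to the double quotient $\mc V=(H\backslash H/H)\times\mc Z=BH\times\mc Z$. The weight filtration shows that $\DCoh(\mc V)$ is generated by the objects $\chi\boxtimes F$.
\end{proof}

\subsection{Splittings}

\begin{lemma}\label{split}
\begin{enumerate}
\item For $p\colon B/B\to P/P$, the sheaf $\OO$ is a retract of $p_*\OO$.
\item Suppose the torsion primes of $G^\vee$ are invertible in $k$. For $\mu\colon G\times^B\mf n^\perp\to\mf g^*$, the sheaf $\OO$ is a $G\times\Gm$-equivariant retract of $\mu_*\OO$, up to a twist by a character of $\Gm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $P\times^BB\to P$ and $\mu$ are proper maps between smooth $\ZZ$-schemes of equal dimension. Their relative canonical bundles are equivariantly trivial, up to a $\Gm$-twist in the second case. Grothendieck duality thus gives a trace map from the pushforward of $\OO$ to $\OO$. The trace of an invariant function $f$ may be computed at regular semisimple points over $\overline{\mathbb Q}$. There it is the sum over the fiber of $f$ divided by the Jacobian.

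In case (1), let $L$ be the Levi factor of $P$. The Jacobian at $t\in T$ is $\det(\operatorname{Ad}t^{-1}-1\mid\mf p/\mf b)$. By the Weyl denominator formula for $L$, the trace of $1$ is
\[
\pm\sum_{w\in W_L}\ \prod_{\alpha\in\Phi_L^+}(1-e^{-w\alpha})^{-1}=\pm1.
\]

In case (2), the Jacobian at a point of $\mf t^*$ is $\pm\prod_{\alpha>0}\alpha^\vee$. An element $f\in\Sym^{\dim\mf n}X_*(T)$ is a $B$-invariant function on $\mf n^\perp$, through $\mf n^\perp\to\mf t^*$. Its trace is the integer $\pm\sum_{w}w(f/\prod_{\alpha>0}\alpha^\vee)$. These integers form the ideal generated by the torsion index of $G^\vee$, whose prime divisors are the torsion primes \cite{Dem}. So some $f$ has trace invertible in $k$.
\end{proof}

\subsection{Bounded cohomology}

We use the theorem of Touz\'e--van der Kallen \cite{TvdK}: if a reductive group $L$ over a field acts on a finitely generated commutative algebra $A$, and $N$ is a finitely generated equivariant $A$-module, then $H^*(L,N)$ is finitely generated over $H^*(L,A)$.

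\begin{lemma}\label{cfg}
Let $L$ be split reductive over $k$, and $N$ a finitely generated $k[L\times L]$-module, equivariant for conjugation. Then $H^n(L,N)=0$ for $n\gg0$.
\end{lemma}

\begin{proof}
Suppose $k$ is a field. For a dual Weyl module $\nabla$, the module $\nabla\otimes k[L\times L]$ has a good filtration, hence no higher cohomology \cite[II.4.13, II.4.20--21]{J}. In particular $H^*(L,k[L\times L])$ is concentrated in degree zero, and the quoted theorem applies.

Suppose $k$ is Dedekind. If a complex of $k$-modules has no cohomology in degrees $\geq n$ after base change to the fraction field and to each residue field, then it has none in degrees $>n$. So the modules $\nabla\otimes k[L\times L]$ have bounded cohomology. Over the fraction field, $N$ lies in the thick subcategory they generate. The same is therefore true over some $k[1/f]$, which bounds the cohomology of $N$ uniformly at the primes not dividing $f$. The field case bounds it at the finitely many remaining primes.
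\end{proof}

For $P\supset B$, choose a cocharacter $\lambda$ of $T$ such that $\mf p$ is the sum of the $\lambda$-weight spaces of weight $\leq0$ in $\mf g$. Then $k[M_P]$ has weights $\geq0$, and $\mf g/\mf p$ has weights $\geq1$.

\begin{lemma}\label{weight}
Let $N=\bigoplus N_j$ be a finitely generated $P$-equivariant module over $k[M_P]\otimes\Sym(\mf g/\mf p)$, graded by polynomial degree. Then $H^n(P,N_j)=0$ for all but finitely many $(n,j)$. If all $\lambda$-weights of $N$ are positive, then $H^*(P,N)=0$.
\end{lemma}

\begin{proof}
Write $P=L\ltimes R$, with $\lambda$ central in $L$. Then $R\Gamma(P,N)$ is the $L$-cohomology of the normalized cochain complex, whose terms are $N\otimes(k[R]/k)^{\otimes m}$. Only its weight zero part contributes. The weights of $N$ are bounded below, and those of $k[R]/k$ are positive. So the weight zero part involves finitely many $m$ and $j$, and vanishes if $N$ has positive weights. Its terms are finitely generated over $k[L\times L]$, the weight zero part of the ring. Apply Lemma \ref{cfg}.
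\end{proof}

\begin{lemma}\label{flag}
If $\nu$ is a sum of distinct negative roots, then $R\Gamma(G/B,\OO(\nu))$ is either zero or the trivial representation $k[-d]$, for some $d\geq0$.
\end{lemma}

\begin{proof}
This is the computation in \cite[II.6.18]{J}. Write $\nu=w\cdot\nu'$ for the dot action, with $\nu'+\rho$ dominant. Then $\nu'\leq0$, since $\nu+\rho$ is a weight of the Weyl module of highest weight $\rho$. Over a field, strong linkage \cite[II.6.13--15]{J} shows that the cohomology vanishes unless $\nu'=0$, and is then $k[-\ell(w)]$. The statement over $\ZZ$, and hence over $k$, follows.
\end{proof}

\subsection{Convex sets of Borel subgroups}

The center conjecture is the following theorem, completed in \cite{RC}; see also \cite{MW} for the top-dimensional case, which is all we need. \emph{A convex subcomplex of a thick spherical building is either a subbuilding, or contains a point fixed by all automorphisms of the building that preserve the subcomplex.}

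\begin{lemma}\label{center}
Let $U$ be an integral stack with a $G$-torsor, and $\mc G$ its automorphism group scheme. Let $\mc B\subset\mc G$ be a Borel subgroup, and $\Gamma\subset\mc G(U)$ a finitely generated subgroup. After shrinking $U$, there are Borel subgroups $\mc B_1,\dots,\mc B_n$ in constant relative positions, and a parabolic $\mc P$, such that:
\begin{enumerate}
\item each $\mc B_m$ is a $\Gamma$-conjugate of $\mc B$, or lies on a minimal gallery between two earlier terms;
\item $\Gamma\subset\mc P(U)$, and $\mc P$ contains two terms, possibly equal, with opposite images in its reductive quotient.
\end{enumerate}
\end{lemma}

\begin{proof}
Work first at a geometric generic point. Let $\mc K$ be the smallest set of chambers that contains $\Gamma\cdot\mc B$ and is closed under minimal galleries. It is $\Gamma$-stable, and its faces form a convex subcomplex \cite[\S4.11]{AB}. If this is a subbuilding, then $\mc K$ contains two opposite chambers, and we take $\mc P=\mc G$. Otherwise $\Gamma$ normalizes, hence lies in, a proper parabolic containing a chamber of $\mc K$. The chambers of $\mc K$ in this parabolic form a convex $\Gamma$-stable set in the building of its reductive quotient. We conclude by induction on the semisimple rank.

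Only finitely many chambers are needed to construct the final pair. The relative position of two Borel subgroups is constant on a dense open substack. On that substack, the minimal gallery of a given type between them is unique and is defined in families. So all the chambers, and $\mc P$, spread out. Finally $\Gamma\subset\mc P(U)$ because $U$ is reduced.
\end{proof}

\section{Traces of affine Hecke categories}

\subsection{Full faithfulness}

\begin{prop}[cf.\ \cite{BNP,Zhu}]\label{ff}
The functor $\pi_*\delta^*$ identifies $\Tr(\mc H,\mc H_q)$ with the thick subcategory $\mc T\subset\DCoh(\Loc)$ generated by $\pi_*\delta^*\mc H_q$.
\end{prop}

\begin{proof}
Put $\mathbb X=X\times X$ and $\mathbb Y=Y\times Y$. Let $Y_1,Y_q\to\mathbb Y$ be the diagonal and the graph of $\phi$. Write $[Z,Z']=\QC^!(Z\times_{\mathbb Y}Z')$. Composition of kernels
\[
[Z,\mathbb X]\otimes[\mathbb X,Z']\to[Z,Z']
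\]
is pullback along a base change of the diagonal of $\mathbb X$, followed by pushforward along a base change of $\mathbb X\to\mathbb Y$. It preserves compact objects.

By Lemma \ref{solv}(3), the ind-completion of the trace is the geometric realization of the bar complex
\[
[Y_1,\mathbb X]\otimes[\mathbb X,\mathbb X]^{\otimes\bullet}\otimes[\mathbb X,Y_q].
\]
Its terms are $\QC^!$ of the corresponding products, and it is augmented to $[Y_1,Y_q]=\QC^!(\Loc)$. By the Beck--Chevalley criterion \cite[Corollary 4.7.5.3]{HA}, the functor from the realization is fully faithful provided that composition at the first copy of $\mathbb X$ commutes with the right adjoints of the structure maps at the remaining copies.

The only maps that share a tensor factor with the first composition are those composing at the second copy. So we must consider the square formed by the two ways of composing
\[
[Y_1,\mathbb X]\otimes[\mathbb X,\mathbb X]\otimes[\mathbb X,Z']\to[Y_1,Z'],\qquad Z'\in\{\mathbb X,Y_q\}.
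\]
The right adjoint of composition is $!$-pullback along a proper quasi-smooth map, followed by affine pushforward. Both functors to be compared are therefore pull-push through $Y_1\times_{\mathbb Y}\mathbb X\times_{\mathbb Y}\mathbb X\times_{\mathbb Y}Z'$, and the comparison map is a composite of base change isomorphisms.

The image is generated by the compositions of pairs $K'\in\mc H$, $K\in\mc H_q$. These are the objects $\pi_*\delta^*(K'*K)$.
\end{proof}

\subsection{The essential image}

Introduce the locus $V=(M\times_GB)/B$ where $c\in B$, and the maps
\[
\Loc\xleftarrow{\ \varpi\ }C/B\xrightarrow{\ i\ }V,\qquad j_P\colon\Loc_P\to M_P/P.
\]
Here $\varpi$ is a $G/B$-bundle, and $i$ is a base change of the identity section $BB\to B/B$. Define thick subcategories of $\DCoh(\Loc)$ by their generators:
\[
\mc S:\ \varpi_*i^*\DCoh(V),\qquad
\mc E_0:\ \rho_{P*}j_P^*\Perf(M_P/P),\qquad
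\mc E:\ \rho_{P*}\Perf(\Loc_P).
\]
Clearly $\mc E_0\subset\mc E$. The following will be proved in \S\ref{keyproof}.

\begin{prop}\label{key}
$\mc S\subset\mc E_0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
We establish four assertions.

\medskip\noindent\emph{(1) $\mc T\subset\mc S$.}
We have
\[
\St_q=\{(a,a',b)\in B\times B\times G: b^{-1}a^qb=a'\}/(B\times B).
\]
Let $Z_1=\St_q\times_{BB\times BB}BB$, which is smooth over $\St_q$. Since $c(a,b)=a^{-1}a'$, we may identify $Z_1$ with $((B\times G)\times_GB)/B$. This gives a closed immersion $z\colon Z_1\to V$, and $X\times_Y\Loc=Z_1\times_VC/B$. By base change, $\pi_*\delta^*K=\varpi_*i^*z_*(K|_{Z_1})$.

\medskip\noindent\emph{(2) $\mc E_0\subset\mc T$.}
Let $p\colon(B\times P)/B\to M_P/P$ be the base change of $B/B\to P/P$. By Lemma \ref{split}(1), $\Perf(M_P/P)$ is generated by pushforwards along $p$.

Let $B\times B$ act on $B\times P$ by $(x,y)(a,b)=(xax^{-1},xby^{-1})$. By Lemma \ref{solv}(2), $\DCoh((B\times P)/B)$ is generated by the pullbacks $r^*K$ of perfect complexes $K$ on $(B\times P)/(B\times B)$. Pull $K$ back to the quasi-smooth stack $X\times_{\phi,P/P}X$, and push it forward along the closed immersion of this stack into $\St_q$. We obtain $K'\in\mc H_q$, and base change gives $\pi_*\delta^*K'=\rho_{P*}j_P^*p_*r^*K$.

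\medskip\noindent\emph{(3) Objects of $\mc E$ satisfy {\rm(c)}.}
Let $K\in\Perf(\Loc_P)$ and $F'\in\DCoh(\Loc)$. Then
\[
R\Hom(\rho_{P*}K,F')=R\Gamma(\Loc_P,K^\vee\otimes\rho_P^!F').
\]
The complex $K^\vee\otimes\rho_P^!F'$ is bounded below, and its cohomology modules $N^n$ are finitely generated over $k[M_P]$. By Lemma \ref{weight}, it suffices to show that $N^n$ has positive $\lambda$-weights for $n\gg0$.

This concerns only the action of $\Gm$ through $\lambda$. On an affine derived scheme, $\Gm$-equivariant perfect complexes are generated by twists of $\OO$. So it suffices to show that the lowest weight of $H^n(\rho_P^!F')$ tends to $+\infty$. Factor $\rho_P$ as
\[
\Loc_P\xrightarrow{\ \rho'\ }(M_P\times_G\{1\})/P\xrightarrow{\ \rho''\ }\Loc .
\]
The map $\rho''$ is proper and quasi-smooth, so $F''=\rho''^!F'$ is coherent, and its weights are bounded below. The map $\rho'$ is a base change of $\operatorname{Spec}k\to P\times_G\{1\}$. Using the big cell of $G/P$, we identify $P\times_G\{1\}$, $\Gm$-equivariantly, with the spectrum of the exterior algebra on $(\mf g/\mf p)^*[1]$. The Koszul resolution of $k$ then filters $\rho'_*\rho'^!F''$ with graded pieces
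\[
F''\otimes\Sym^m(\mf g/\mf p)[-2m],\qquad m\geq0.
\]
Since $\Sym^m(\mf g/\mf p)$ has weights $\geq m$, the claim follows.

\medskip\noindent\emph{(4) Objects satisfying {\rm(b)} lie in $\mc S$.}
For coherent $F$, put $S(F)=\varpi_*i^!i_*\varpi^*F$. This lies in $\mc S$, because $i^!$ and $i^*$ differ by a shift and a character of $B$.

The functor $i^!i_*$ has a finite filtration with graded pieces $\Lambda^m\mf b[-m]\otimes(-)$, and the piece $m=0$ is the unit of adjunction. It comes from the Postnikov filtration of the dualizing complex of $\{1\}\times_B\{1\}$. Each $\Lambda^m\mf b$ is filtered by characters that are sums of distinct negative roots, and $\varpi_*\varpi^*F=F$. By Lemma \ref{flag}, the fiber $J(F)$ of the unit $F\to S(F)$ is thus a finite iterated extension of objects $F[-d]$ with $d\geq2$.

Iterating, we get maps $J^n(F)\to F$ with cones in $\mc S$, where $J^n(F)$ is a finite iterated extension of objects $F[-d]$ with $d\geq2n$. If $F$ satisfies (b), this map is zero for large $n$. Then $F$ is a retract of its cone.

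\medskip
By (4), Proposition \ref{key} and (3), we have
\[
\{F\text{ satisfying (b)}\}\subset\mc S\subset\mc E_0\subset\mc E\subset\{F\text{ satisfying (c)}\}\subset\{F\text{ satisfying (b)}\}.
\]
These categories therefore coincide. By (1) and (2) they equal $\mc T$, and Proposition \ref{ff} finishes the proof.
\end{proof}

\subsection{Analysis of loops}

Fix an integral locally closed substack $u\colon U\to C/B$. It carries a form $\mc G$ of $G$, a Borel subgroup $\mc B$, and sections $a,b\in\mc G(U)$ with $c(a,b)=1$. Let $\Gamma$ be the group generated by $a$ and $b$.

For a smooth pointed $U$-scheme $D$, put $\Omega D=U\times_DU$, with projection $\pr$ to $U$. We have $\Omega\mc G=U\times_{M/G}\Loc$. Let $\iota\colon\Omega\mc G\to\Loc$ be the second projection.

By the Eckmann--Hilton argument, homotopy classes of $U$-maps $\Omega D\to\Omega\mc G$ form an abelian group $A(D)$. Its law, written additively, is given both by composition of loops and by multiplication in $\mc G$. The group $\Gamma$ acts on $A(D)$ by conjugation.

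\begin{defn}
Let $Q_1,\dots,Q_n\subset\mc G$ be smooth closed subgroups, and let $D$ be their product over $U$. Let $h\in A(D)$ be the sum of the maps induced by the inclusions. Define $\langle Q_1,\dots,Q_n\rangle\subset\QC^!(\Loc)$ to be the localizing subcategory generated by
\[
(\iota h)_*\pr^*F,\qquad F\in\DCoh(U).
\]
\end{defn}

The order of the $Q_m$ is irrelevant. We write $\bQ$ for an arbitrary list of such subgroups.

\begin{lemma}\label{rules}
\begin{enumerate}
\item $\langle Q,\bQ\rangle\subset\langle\bQ\rangle$.
\item If $Q'\subset Q$, then $\langle Q',Q,\bQ\rangle=\langle Q,\bQ\rangle$.
\item Let $\mc B_1,\mc B_2$ be Borel subgroups in constant relative position. Let $Q$ be either a Borel subgroup on a minimal gallery between them, or a parabolic containing both in whose reductive quotient they are opposite. Then $\langle Q,\mc B_1,\mc B_2,\bQ\rangle=\langle\mc B_1,\mc B_2,\bQ\rangle$.
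\end{enumerate}
\end{lemma}

\begin{proof}
(1) The structure sheaf of $\Omega Q$ has a finite Postnikov filtration, whose pieces are shifts of vector bundles on the identity section $U$.

(2) The shear automorphism of $\Omega Q'\times_U\Omega Q$ turns the multiplication map to $\Omega Q$ into the projection. So adding $Q'$ to the list replaces $F$ by $F\otimes\pr_*\OO_{\Omega Q'}$. This complex is coherent and has $F$ as a retract.

(3) Put $Q_m=Q\cap\mc B_m$ and $H=\mc B_1\cap\mc B_2$. Locally on $U$, the groups $Q,\mc B_1,\mc B_2$ share a maximal torus. Comparing roots, we see that the $Q_m$ are smooth, that $H\subset Q$, and that $\Lie Q=\Lie Q_1+\Lie Q_2$. So multiplication $Q_1\times_UQ_2\to Q$ is smooth, and its fiber over the identity is $H$. The associated fiber sequence gives a Cartesian square
\[
\begin{array}{ccc}
\Omega Q_1\times_U\Omega Q_2&\longrightarrow&U\\
\downarrow&&\downarrow\\
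\Omega Q&\longrightarrow&H.
\end{array}
\]
The $U$-scheme $H$ is pulled back from the adjoint quotient of some $B\cap wBw^{-1}$. By Lemma \ref{solv}(1), the structure sheaf of its identity section lies in the thick subcategory generated by line bundles from $U$. By base change, the same is true of the pushforward of $\OO$ along the left vertical map.

It follows that $\langle Q_1,Q_2,\bQ'\rangle\subset\langle Q,\bQ'\rangle$ for any list $\bQ'$. Using (2) and (1), we obtain
\[
\langle\mc B_1,\mc B_2,\bQ\rangle=\langle Q_1,Q_2,\mc B_1,\mc B_2,\bQ\rangle\subset\langle Q,\mc B_1,\mc B_2,\bQ\rangle\subset\langle\mc B_1,\mc B_2,\bQ\rangle.\qedhere
\]
\end{proof}

\begin{lemma}\label{transport}
After shrinking $U$, independently of $Q$ and $\bQ$, we have $\langle Q,\bQ\rangle=\langle\gamma Q\gamma^{-1},\bQ\rangle$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
The map $\iota$ factors through the fiber of $c\colon\mc G\times_U\mc G\to\mc G$ over the identity. Inside this fiber, $\Omega\mc G$ is the part lying over the section $(a,b)$. Hence $\iota$ is invariant under translation of $\Omega\mc G$ by the image under $c$ of loops based at $(a,b)$.

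Put $a_1=b^{-1}ab$, so that $a_1^q=a$. We have
\[
c(a,by)=a^{-1}y^{-1}ay,\qquad c(ax,b)=x^{-1}\prod_{m=q-1}^{0}(b^{-1}a^{-m})\,x\,(b^{-1}a^{-m})^{-1}.
\]
So on loops, and likewise on tangent vectors, $c$ induces the map
\begin{equation}\label{fox}
(x,y)\longmapsto\Big(\sum_{m=0}^{q-1}a_1^{-m}b^{-1}-1\Big)x+(1-a^{-1})y .
\end{equation}
Therefore, for $h\in A=A(D)$, the homotopy class of $\iota h$ depends only on $h$ modulo the image $I\subset A$ of \eqref{fox}.

We claim that $(1-a_1)A\subset(1-a)A$ after shrinking $U$. For $q=1$ we have $a_1=a$. Suppose $q>1$. Since $a_1$ is conjugate to $a_1^q$, its eigenvalues in any representation are roots of unity of order prime to $q$. There are two cases.

If the generic point of $U$ has positive characteristic, then $a_1$ has finite order prime to $q$. So it is a power of $a_1^q=a$, and the claim follows.

If the generic point has characteristic zero, then $\operatorname{Ad}a_1$ is killed by some $(t^n-1)^d$ with $n$ prime to $q$. The map $t\mapsto t^q$ is an automorphism of $\mathbb Q[t]/(t^n-1)^d$. Hence $1-\operatorname{Ad}a_1=(1-\operatorname{Ad}a)\,g(\operatorname{Ad}a)$ for some $g\in\mathbb Q[t]$. Over $\mathbb Q$ there is an equivariant map $G\to\mf g$ that sends $1$ to $0$ and is \'etale there. Shrink $U$ so that this map and $g$ are defined over it. Then $\Omega\mc G\simeq\Omega\Lie\mc G$, so $A$ is a module over $\operatorname{End}(\Lie\mc G)$, compatibly with $\Gamma$. The claim follows.

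The claim and \eqref{fox} show that every $h\in A$ satisfies
\[
h\equiv ah,\qquad h\equiv q\,b^{-1}h\pmod I .
\]
Apply this to the summand of $h$ coming from $Q$. Multiplication by $q$ on $\Omega Q$ is induced by $x\mapsto x^q$, which is \'etale at the identity, so it is an automorphism over $U$. This proves the lemma for $\gamma=a$ and $\gamma=b^{-1}$. Since $Q$ is arbitrary, it holds for all $\gamma$.
\end{proof}

\subsection{Generation by parabolic induction}\label{keyproof}

\begin{proof}[Proof of Proposition \ref{key}]
For $K\in\DCoh(V)$, the object $i^*K$ is a retract of $i^*i_*i^*K$. So it suffices to show that $\Psi=\varpi_*i^*i_*$ takes $\DCoh(C/B)$ into $\operatorname{Ind}\mc E_0$. By Lemma \ref{dev}, we need only treat $u_*\DCoh(U)$, for a sufficiently small dense open $U$ in each integral closed substack.

Since $U\times_VC/B=\Omega\mc B$, base change shows that $\Psi(u_*F)\in\langle\mc B\rangle$. Shrink $U$ so that Lemmas \ref{center} and \ref{transport} apply, and take $\mc B_1,\dots,\mc B_n,\mc P$ as in the former.

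Starting from the list $(\mc B)$, adjoin the $\mc B_m$ one at a time. The associated category does not change. Indeed, to adjoin a conjugate of $\mc B$, we repeat $\mc B$ by Lemma \ref{rules}(2) and then conjugate the new copy by Lemma \ref{transport}. To adjoin a term on a minimal gallery, we use Lemma \ref{rules}(3). The same lemma lets us adjoin $\mc P$. Thus
\[
\langle\mc B\rangle=\langle\mc P,\mc B,\mc B_1,\dots,\mc B_n\rangle\subset\langle\mc P\rangle .
\]

Let $P\supset B$ have the type of $\mc P$. Since $a,b\in\mc P(U)$, we obtain a schematic map $f\colon U\to M_P/P$, and $\Omega\mc P=U\times_{M_P/P}\Loc_P$. By base change, the generators of $\langle\mc P\rangle$ are the objects $\rho_{P*}j_P^*f_*F$. The stack $M_P/P$ is regular, so $f_*F$ is a colimit of perfect complexes. Hence $\langle\mc P\rangle\subset\operatorname{Ind}\mc E_0$. This proves the proposition, and with it Theorem \ref{main}.
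\end{proof}

\section{Application: nilpotent singular support}

\subsection{Non-torsion primes}

\begin{proof}[Proof of Theorem \ref{nilp}(1)]
We first show that $\mc T=\mc S$ is contained in $\DCoh_{\mc N}(\Loc)$. For $F=\varpi_*i^*K$, we have
\[
E(F)=\Ext^*_{C\times G/B}(\varpi^*F,i^*K).
\]
Locally on $G/B$, the identity of $G$ is cut out by equations for the varying Borel subgroup together with coordinates along it. The complex $i^*K$ is pulled back from the locus where only the first equations are imposed. So the cohomology operators dual to the remaining coordinates vanish on it. These span the tautological subbundle $\mf b\subset\mf g\otimes\OO_{G/B}$.

A polynomial vanishing on $\mc N$ lies locally in the ideal generated by $\mf b$. It therefore acts by zero on each member of a finite affine cover, and nilpotently on $E(F)$.

Conversely, suppose the torsion primes of $G^\vee$ are invertible, and let $F\in\DCoh_{\mc N}(\Loc)$. We verify condition (b). There is a spectral sequence
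\[
H^n(G,E(F)^j)\Longrightarrow\Ext^{n+j}(F,F).
\]
Regard the even and odd parts of $E(F)$ as coherent sheaves on $\mc Z=(M\times\mf g^*)/(G\times\Gm)$, and let $E$ be either one. Call an object of $\DCoh(\mc Z)$ \emph{small} if its $G$-cohomology is nonzero in only finitely many pairs of degree and $\Gm$-weight. It suffices to show that $E$ is small.

Small objects form a thick subcategory. By Lemma \ref{weight}, it contains the subcategory $\mc D$ generated by pushforwards of coherent complexes from the stacks $(M_P\times\mf p^\perp)/(P\times\Gm)$. We will show that $E\in\mc D$.

By Lemma \ref{split}(2), $E$ is a retract of a twist of $\mu_*\mu^*E$. Here $\mu^*E$ is a coherent complex on $(M\times\mf n^\perp)/(B\times\Gm)$. We have $\mf n^\perp\cap\mc N=\mf b^\perp$ as sets, because any two Borel subgroups share a maximal torus. So $\mu^*E$ is supported where
\[
c(a,b)=1,\qquad v\circ dc=0,\qquad v\in\mf b^\perp .
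\]

At such a point, \eqref{fox} shows that $v$ is fixed by $a$. It is then fixed by $a_1$: the fixed space of $a_1$ is contained in that of $a=a_1^q$, and the two have equal dimension since $a_1$ is conjugate to $a$. Now \eqref{fox} also gives $q\,v\circ b^{-1}=v$. So $\Gamma=\langle a,b\rangle$ preserves the span of $v$.

Apply Lemma \ref{center} to an integral closed substack of the support. The covector $v$ kills the Lie algebras of all $\Gamma$-conjugates of $\mc B$. If it kills those of two Borel subgroups, then it kills that of any Borel subgroup on a minimal gallery between them. It therefore kills every $\Lie\mc B_m$, and hence $\Lie\mc P$. So on a dense open substack $U$, the map to $\mc Z$ factors through $(M_P\times\mf p^\perp)/(P\times\Gm)$. Lemma \ref{dev}, applied to $\mu_*$, gives $\mu_*\mu^*E\in\mc D$.
\end{proof}

\subsection{The group $\mathrm{SL}_2$ in characteristic two}

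\begin{proof}[Proof of Theorem \ref{nilp}(2)]
The identity matrix $z\in\mf g$ is $G$-invariant and spans $\mf t$. The cone $\mc N$ lies in the plane $\{z=0\}\subset\mf g^*$. It is irreducible and contains two distinct lines, so it equals this plane.

We first compute $H^*(G,\Sym\mf g)=H^*(B,\Sym\mf g)$, using the exact sequence
\[
0\to\mf n\otimes\Sym\mf g\to\Sym\mf g\to\Sym(\mf g/\mf n)\to0 .
\]
The last term has weights $m\alpha$ with $m\geq0$, so its $B$-cohomology is $k[z]$, in degree zero. Since $R\Gamma(G/B,\mf n)=k[-1]$, the first term has cohomology $H^{*-1}(G,\Sym\mf g)$. It maps to $H^*(G,\Sym\mf g)$ by multiplication by a class $y\in H^1(G,\mf g)$. As $z$ is invariant, the map to $k[z]$ is onto. So multiplication by $y$ is injective with cokernel $k[z]$, and
\[
H^*(G,\Sym\mf g)=k[z,y].
\]

Let $\Omega=(\{1\}\times_G\{1\})/G$, let $\Delta$ be the structure sheaf of its classical substack $BG$, and put $R=\Ext^*_\Omega(\Delta,\Delta)$. There is a multiplicative spectral sequence
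\[
H^n(G,\Sym^j\mf g)\Longrightarrow R^{n+2j}.
\]
The classes $z$ and $y$ are permanent cycles, because $H^{>0}(G,k)=0$. So the sequence degenerates. Thus $z$ lifts to a nonzerodivisor in $R^2$, and $R/zR$ is nonzero in every degree $3n$. Let $F$ be the cone of $z\colon\Delta[-2]\to\Delta$. Then $\Ext^*(F,\Delta)$ is a shift of $R/zR$, and is unbounded.

Let $\iota\colon\Omega\to\Loc$ be the fiber over $(1,1)\in M$. The operator $z^2$ kills $F$, and hence $\iota_*F$, after forgetting equivariance. Therefore $\iota_*F\in\DCoh_{\mc N}(\Loc)$.

On the other hand, the map \eqref{fox} is zero when $q=1$ and $a=b=1$. So loops in $M$ act trivially on $\Omega$, and base change gives
\[
\iota^*\iota_*F\simeq F\otimes\OO(\Omega M),\qquad \Omega M=\{(1,1)\}\times_M\{(1,1)\}.
\]
This complex has $F$ as a retract. Hence $\Ext^*(\iota_*F,\iota_*\Delta)$ is unbounded. By Theorem \ref{main}(c), $\iota_*F$ does not lie in the trace.
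\end{proof}

\end{document}
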